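\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Isometry-invariant geodesics and Besse spheres]{Isometry-invariant geodesics\\ and spheres all of whose geodesics are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a Riemannian sphere of dimension at least three, every isometry in the identity component of the isometry group has infinitely many invariant geodesics, unless all the geodesics of the metric are closed. The exception is necessary, and the same alternative holds on every closed three-manifold. We deduce this from a rigidity theorem: the geodesics of a Riemannian sphere are all closed if and only if the homology that the free loop space acquires in an interval of lengths of unit size is uniformly bounded.
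\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}
Let $I$ be an isometry of a closed Riemannian manifold $(M,g)$. A non-constant geodesic $\gamma:\R\to M$ is \textbf{$I$-invariant} if $I(\gamma(s))=\gamma(s+\ell)$ for some $\ell>0$ and all $s$. For $I=\id$ these are the closed geodesics. We identify geodesics with the same image. Since the work of Grove \cite{Gro73,Gro74}, the main question on this subject has been to decide which isometries have infinitely many invariant geodesics.

For isometries homotopic to the identity, topology often gives the answer. There are infinitely many invariant geodesics if $M$ is simply connected and its rational cohomology needs two generators, by Grove--Tanaka and Vigu\'e-Poirrier--Sullivan \cite{GT78,Tan82,VS76}. The same holds if $\dim M\geq2$ and $\pi_1(M)$ is infinite abelian, by the theorems of Mazzucchelli \cite{Maz15} and Macarini--Mazzucchelli \cite{MM17}, which extend the one of Bangert--Hingston \cite{BH84}.

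On spheres the answer must depend on the metric. A rotation of the round $S^n$ with $\lfloor(n+1)/2\rfloor$ distinct angles in $(0,\pi)$ has only $\lfloor(n+1)/2\rfloor$ invariant geodesics. Hingston \cite{Hin88} and Rademacher \cite{Rad89} investigated this phenomenon, mostly under non-degeneracy assumptions. For $I=\id$, a recent preprint of OpenAI \cite{OAI26} shows that every Riemannian sphere has infinitely many closed geodesics, and Chen--Deng--Zhang \cite{CDZ26} extended this to the other compact simply connected rank-one symmetric spaces.

Our main result identifies the reason for the failure on the round sphere, and shows that there is no other. A metric is called \textbf{Besse} if all its geodesics are closed.

\begin{thm}\label{t:main}
Let $g$ be a smooth Riemannian metric on $S^n$, $n\geq3$, and let $I$ belong to the identity component of the isometry group of $g$. Then $I$ has infinitely many invariant geodesics, or $g$ is Besse.
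\end{thm}

No non-degeneracy is assumed, and $I$ may have finite or infinite order. In the second alternative all the geodesics have the same minimal period, by Radeschi--Wilking \cite{RW17} for $n\geq4$ and by Dittmer \cite{Dit26} for $n=3$. The theorem passes to finite quotients of spheres. For instance, by Lin--Schmidt \cite{LS17}, an isometry of $\R P^n$, $n\geq4$, in the identity component has infinitely many invariant geodesics unless the curvature is constant. In dimension three no topological assumption is left.

\begin{cor}\label{c:three}
On a closed connected Riemannian three-manifold, every isometry in the identity component of the isometry group has infinitely many invariant geodesics, unless the metric is Besse.
\end{cor}

\subsection{A characterization of Besse spheres}
Theorem~\ref{t:main} follows from a statement in which no isometry appears. Let $\Lambda$ be the free loop space of $M$, let $F:\Lambda\to[0,\infty)$ be the square root of the energy, and set $\Lambda^a=\{F<a\}$. Homology and cohomology have coefficients in $\F=\Z/2$, and dimensions are summed over all degrees. We say that $g$ has \textbf{bounded loop homology} if, for some constant $C$,
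\[
\dim H_*(\Lambda^b,\Lambda^a)\leq C(1+b-a)\qquad\text{for all regular values }0<a<b\text{ of }F.
\]

\begin{thm}\label{t:besse}
A smooth Riemannian metric on $S^n$, $n\geq3$, has bounded loop homology if and only if it is Besse.
\end{thm}

A metric with finitely many closed geodesics has bounded loop homology \cite{GM69}, so this strengthens the main theorem of \cite{OAI26}. It also applies when closed geodesics come in families. For example, if the energy of a Riemannian sphere is Morse--Bott and has finitely many critical manifolds up to iteration, then the metric is Besse. The reversibility of the geodesic flow is essential: both theorems fail for Katok's Finsler metrics \cite{Kat73}.

We owe two things to \cite{OAI26}. One is the uniform filling estimate of Theorem~\ref{t:filling}, which we quote from the preprints \cite{OAI26,CDZ26} and do not reprove. The other is a strategy. There, one counts the reflection-equivariant classes of a sublevel set that do not extend to $\Lambda$, shows that their number cannot decrease when the level is doubled, and finds that in the equality case certain classes appear together with their product with an evaluation class. Smith theory was used in a similar spirit in \cite{She22,CGG24}. The step from coinciding minimax values to periodicity of the flow is in the spirit of Mazzucchelli--Suhr \cite{MS22}.

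Three ingredients are new. We replace the Borel construction by a finite-dimensional truncation of it. This bounds the number of non-extendable classes with no information on indices or on isolation of closed geodesics. We then find a second quantity that is monotone under doubling, and which forces a whole copy of the cohomology of the projectivized tangent bundle to appear at a single level. Finally, we pass from an isometry to the identity through its $2^k$-th roots.

\begin{rem}
We do not settle the case of isometries that are homotopic to the identity but lie outside the identity component, nor that of the complex, quaternionic and Cayley projective spaces.
\end{rem}

\subsection{Organization of the paper}
Sections~\ref{s:energy} and~\ref{s:equivariant} recall the variational setting and the results that we quote. In Sections~\ref{s:topology} and~\ref{s:truncated} we compute the cohomology groups that we need and estimate their filtration. Section~\ref{s:doubling} contains the key statement, Lemma~\ref{l:doubling}. Theorem~\ref{t:besse} is proved in Section~\ref{s:proof_besse}, and Theorem~\ref{t:main} and Corollary~\ref{c:three} in Section~\ref{s:proof_main}.

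\section{Preliminaries}

\subsection{The energy function}\label{s:energy}
For an isometry $I$ of a closed connected Riemannian manifold $(M,g)$, let $\Lambda(M;I)$ be the Hilbert manifold of $W^{1,2}_{\mathrm{loc}}$ curves $\gamma:\R\to M$ with $I(\gamma(s))=\gamma(s+1)$, and set
\[
F(\gamma)=\Big(\int_0^1|\dot\gamma(s)|^2\,ds\Big)^{1/2}.
\]
Thus $\Lambda=\Lambda(M;\id)$, and we identify $M$ with the set of constant loops. The energy $F^2$ is smooth and satisfies the Palais--Smale condition. Its critical points with $F=\ell>0$ are the $I$-invariant geodesics of speed $\ell$ that belong to $\Lambda(M;I)$.

We use the following standard facts \cite{Kli78,Gro73}. The critical values of $F$ form a closed set of measure zero. The gradient flow identifies sublevel sets that are not separated by a critical value, and it retracts the small sublevel sets of $\Lambda$ onto $M$. A sublevel set at a regular value is homotopy equivalent to a compact manifold of broken geodesics. All this can be done equivariantly for the finite groups considered below, by choosing an invariant set of break times.

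The next lemma is due to Grove \cite[Theorem~2.4]{Gro74}, Grove--Tanaka \cite{GT78} and Tanaka \cite{Tan82}. For $I=\id$ it goes back to Gromoll--Meyer \cite{GM69}.

\begin{lem}\label{l:GT}
If $I$ has finitely many invariant geodesics, then they are all closed, and the local homology groups of the critical circles of $F^2$ on $\Lambda(M;I)$ have uniformly bounded total dimension.\hfill\qed
\end{lem}

From here until the end of Section~\ref{s:proof_besse}, $M=S^n$ with $n\geq3$, and $g$ is an arbitrary smooth metric. Part (i) of the next theorem is the filling theorem of \cite{OAI26}, and part (ii) is the resonance theorem of Hingston--Rademacher \cite{HR13}. We state both in the form established in \cite{CDZ26}.

\begin{thm}\label{t:filling}
There are $C_0,D,\lambda>0$ such that, for every degree $j$ and every $a>0$:
\begin{itemize}
\item[(i)] a class of $H_j(\Lambda^a,M)$ that vanishes in $H_j(\Lambda,M)$ already vanishes in $H_j(\Lambda^{a+D},M)$;
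\item[(ii)] the map $H_j(\Lambda^a,M)\to H_j(\Lambda,M)$ is zero if $a<\lambda j-C_0$, and is surjective if $a>\lambda j+C_0$.\hfill\qed
\end{itemize}
\end{thm}

\subsection{Equivariant cohomology}\label{s:equivariant}
The involutions $(r\gamma)(s)=\gamma(-s)$ and $(\tau\gamma)(s)=\gamma(s+\frac12)$ of $\Lambda$ preserve $F$. We set
\[
G=\{1,r,\tau,r\tau\},\qquad R=\{1,r\}.
\]
Then $H^*(BG)=\F[w,v]$, where the classes $w$ and $v$ of degree one are the characters with kernels $\{1,\tau\}$ and $R$ respectively, and $H^*(BR)=\F[w]$. Every pair of $G$-spaces has a Gysin sequence in Borel cohomology
\begin{equation}\label{e:gysin}
\cdots\to H_G^{j-1}\xrightarrow{\ v\ }H_G^j\xrightarrow{\ \rho\ }H_R^j\xrightarrow{\ \partial\ }H_G^j\xrightarrow{\ v\ }H_G^{j+1}\to\cdots,
\end{equation}
where $\rho$ is the restriction to the subgroup. The evaluation $\gamma\mapsto\gamma(0)$ is $R$-invariant, so the generator of $H^n(S^n)$ pulls back to a class $e\in H^n_R(\Lambda)$.

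The map $\gamma\mapsto\gamma(2\,\cdot)$ identifies $\Lambda$, as an $R$-space, with the fixed point set of $\tau$, and it multiplies $F$ by two. In particular, if $2a$ is a regular value then so is $a$. Restriction to this fixed point set gives an $\F[w,v]$-linear map
\[
f:H_G^*(\Lambda,M)\to H_R^*(\Lambda,M)\otimes\F[v].
\]
We use the same letter for the analogous maps of other pairs.

\subsection{Topology of the free loop space}\label{s:topology}
Set
\[
\nu=2n-2,\qquad d_m=m\nu-n+1,\qquad A=H_G^*(\Lambda,M),\qquad B=H_R^*(\Lambda,M).
\]
The following computation is close to those in \cite{Hin84,OAI26}. We prove it in the form that we need.

\begin{lem}\label{l:global}
There are classes $\tilde b_m\in A$ of degree $d_m$, for all $m\geq1$, and $\tilde c_m\in A$ of degree $d_m+n$, for even $m$, with the following properties. Set $b_m=\rho\tilde b_m$.
\begin{itemize}
\item[(i)] $B$ is a free $\F[w]/(w^n)$-module with basis $\{b_m,eb_m\mid m\geq1\}$.
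\item[(ii)] If $m$ is even, $\rho\tilde c_m=eb_m$.
\item[(iii)] If $m$ is odd, $f\tilde b_m=0$.
\item[(iv)] All the classes $\tilde b_m$ and $\tilde c_m$ are annihilated by $w^{3n}$.
\end{itemize}
\end{lem}

\begin{proof}
The statement does not involve $g$, so we use the round metric. Its energy is Morse--Bott. The $m$-fold great circles $s\mapsto x\cos(2\pi ms)+u\sin(2\pi ms)$ form a critical manifold $\Sigma_m$ of index $d_m$, which is the manifold of orthonormal pairs $(x,u)$ in $\R^{n+1}$. Let $\Lambda_m$ be a sublevel set between $\Sigma_m$ and $\Sigma_{m+1}$, and let $\Lambda_0=M$. We call $(\Lambda_m,\Lambda_{m-1})$ the $m$-th stage. By the Thom isomorphism, its equivariant cohomology is free of rank one over that of $\Sigma_m$. Moreover, for both groups,
\begin{equation}\label{e:connectivity}
H^j_G(\Lambda,\Lambda_m)=H^j_R(\Lambda,\Lambda_m)=0\qquad\text{if }j<d_{m+1}=d_m+\nu.
\end{equation}
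Hence the Thom class of the $m$-th stage extends uniquely to $\tilde b_m\in H_G^{d_m}(\Lambda,\Lambda_{m-1})$. We use the same names for classes of $(\Lambda,\Lambda_{m-1})$ and for their images in $A$ or $B$. Such a class comes from $(\Lambda,\Lambda_m)$ as soon as it vanishes on the $m$-th stage. We will use \eqref{e:connectivity} together with the inequality $n<\nu$.

We have $r(x,u)=(x,-u)$, so $\Sigma_m/R$ is the projectivized tangent bundle of $S^n$. As the Stiefel--Whitney classes of $S^n$ vanish, $H_R^*(\Sigma_m)=\F[w,e]/(w^n,e^2)$. The classes $w^ib_m$ and $w^ieb_m$, $0\leq i<n$, thus restrict to a basis of the $m$-th stage, and together they form a basis of $B$. By \eqref{e:connectivity}, $w^nb_m=0$. This proves (i).

Let $m$ be odd. Then $\tau(x,u)=(-x,-u)$, and $\Sigma_m/G$ is the manifold of ordered pairs of orthogonal lines. The two tautological line bundles have classes $v$ and $v+w$. So $H_G^*(\Sigma_m)=\F[w,v]/(h,v^{n+1})$ for a polynomial $h$ of degree $n$, and this ring vanishes in degrees greater than $2n-1$. By \eqref{e:connectivity}, $h\tilde b_m=0$, and also $v^{n+1}\tilde b_m=0$ if $n\geq4$. If $n=3$, the class $v^{n+1}\tilde b_m$ is a multiple of $\tilde b_{m+1}$. It vanishes in $A$ in this case too, because $\rho$ annihilates it while $b_{m+1}\neq0$. It follows that $w^{2n}\tilde b_m=0$. Since the target of $f$ has no $v$-torsion, (iii) follows as well.

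Let $m$ be even. Then $\tau$ acts trivially on $\Sigma_m$, so $H_G^*(\Sigma_m)=H_R^*(\Sigma_m)\otimes\F[v]$. On the $m$-th stage, therefore, $w^n=0$, $\rho$ is surjective, and $\partial=0$. By \eqref{e:connectivity} we get $w^n\tilde b_m=0$ and $\partial(eb_m)=0$. The second equality gives $\tilde c_m\in H_G^{d_m+n}(\Lambda,\Lambda_{m-1})$ satisfying (ii). The class $w^n\tilde c_m$ comes from $H_G^{d_{m+1}+2}(\Lambda,\Lambda_m)$. As $2<\nu$, this group injects into the cohomology of the $(m+1)$-th stage, which is generated by $\tilde b_{m+1}$ over $\F[w,v]$. Hence $w^n\tilde c_m\in\F[w,v]\,\tilde b_{m+1}$, and $w^{3n}\tilde c_m=0$.
\end{proof}

\subsection{The truncated Borel construction}\label{s:truncated}
Let $G$ act on every sphere $S^{k-1}$ through the character $w$: the element $r$ is the antipodal map, and $\tau$ is the identity. We fix an integer
\[
N\geq4n,\qquad N\equiv1\pmod{2\nu},
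\]
and we write $S=S^{N-1}$. For a pair of $R$-spaces, set $\cB^*(X,X')=H_R^*(X\times S,X'\times S)$. For $0<a\leq\infty$, with $\Lambda^\infty=\Lambda$, we define
\[
\cA_a=H_G^*(\Lambda^a\times S,M\times S),\qquad \cB_a=\cB^*(\Lambda^a,M).
\]
We have maps $\rho:\cA_a\to\cB_a$ and $f:\cA_{2a}\to\cB_a\otimes\F[v]$, and $e$ acts on $\cB_a$. The restriction of $x\in\cB_\infty$ to $\cB_a$ is denoted by $x|_a$.

\begin{lem}\label{l:truncated}
There are graded $\F[w]$-submodules $\cO$ and $\cE$ of $\cB_\infty$ such that:
\begin{itemize}
\item[(i)] $\cB_\infty=\cO\oplus e\cO\oplus\cE$, and the three summands are free over $\F[w]/(w^n)$, with at most four basis elements altogether in each degree;
\item[(ii)] modulo $2\nu$, the basis elements of $\cO$ have degree $n-1$, and those of $\cE$ have degree $1-n$ or $1$;
\item[(iii)] $\cO$ has a basis element of degree $d_m$ for every odd $m$;
\item[(iv)] $\cE\subset\rho(\cA_\infty)$ and $\cO\subset\rho(\ker f)$.
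\end{itemize}
\end{lem}

\begin{proof}
For either group, the product of $(\Lambda,M)$ with $S^{k-1}$ has a Gysin sequence
\[
\cdots\xrightarrow{\,w^k\,}H^j(\Lambda,M)\xrightarrow{\ p\ }H^j(\Lambda\times S^{k-1},M\times S^{k-1})\xrightarrow{\ \pi\ }H^{j-k+1}(\Lambda,M)\xrightarrow{\,w^k\,}\cdots
\]
in equivariant cohomology. For the group $R$ and $k=N$, it reduces to
\begin{equation}\label{e:short}
0\to B\xrightarrow{\ p\ }\cB_\infty\xrightarrow{\ \pi\ }B\to0.
\end{equation}
Let $i_!$ be the push-forward along the inclusion $S^{3n-1}\subset S$. It commutes with $w$, $\rho$ and $f$, and it satisfies $\pi i_!=\pi$ and $i_!p=p\,w^{N-3n}$. Since $w^{N-3n}B=0$, we have
\begin{equation}\label{e:push}
\pi z=0\ \Longrightarrow\ i_!z=0,\qquad\text{for }z\in H_R^*(\Lambda\times S^{3n-1},M\times S^{3n-1}).
\end{equation}

Let $x$ be one of the classes $\tilde b_m$, $\tilde c_m$. By Lemma~\ref{l:global}(iv), $x=\pi u$ for some $u\in H_G^*(\Lambda\times S^{3n-1},M\times S^{3n-1})$. Set $x'=i_!u\in\cA_\infty$. Then $\pi x'=x$, and $\deg x'=\deg x+N-1\equiv\deg x$ modulo $2\nu$. Applying \eqref{e:push} to $w^n\rho u$ gives $w^n\rho x'=0$. If $fx=0$, we can apply \eqref{e:push} to the coefficients of the polynomial $fu$, and we get $fx'=0$.

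Let $\cO$ be generated over $\F[w]$ by the classes $\rho px$ and $\rho x'$, where $x=\tilde b_m$ with $m$ odd. Let $\cE$ be generated by the classes $\rho px$ and $\rho x'$, where $x=\tilde b_m$ or $\tilde c_m$ with $m$ even. All these generators are annihilated by $w^n$. The four assertions now follow from \eqref{e:short} and Lemma~\ref{l:global}.
\end{proof}

Let $V_a\subset\cB_a$ be the image of $\cB_\infty$. For a finite-dimensional $\F[w]/(w^n)$-module $V$, set
\[
\kappa(V)=\dim V-n\dim w^{n-1}V.
\]
This is the total dimension of the non-free cyclic summands of $V$. So $\kappa(V)\geq0$, with equality exactly when $V$ is free. If $a$ is a regular value, $\cB_a$ is finite-dimensional, and we set
\[
\delta(a)=\dim\cB_a-\dim V_a.
\]
Both $\delta(a)$ and $\kappa(V_a)$ are locally constant on the set of regular values.

\begin{lem}\label{l:bounds}
There are constants $C_1,D_1$ with the following properties.
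\begin{itemize}
\item[(i)] The map $\cB^j_\infty\to\cB^j_a$ is zero if $a<\lambda j-C_1$, and is injective if $a>\lambda j+C_1$.
\item[(ii)] If $a$ is regular and $b\geq a+D_1$, then $\delta(a)\leq N\dim H_*(\Lambda^b,\Lambda^a)$.
\item[(iii)] The numbers $\kappa(V_a)$ are bounded.
\end{itemize}
\end{lem}

\begin{proof}
If $a<\lambda j-C_0$, the map $H_j(\Lambda^a,M)\to H_j(\Lambda^{a+D},M)$ is zero by Theorem~\ref{t:filling}. If $a>\lambda j+C_0$, the map $H_j(\Lambda,\Lambda^a)\to H_j(\Lambda,\Lambda^{a+D})$ is zero. Indeed, by Theorem~\ref{t:filling}(i) its image comes from $H_j(\Lambda,M)$, and by Theorem~\ref{t:filling}(ii) this group comes from $H_j(\Lambda^{a+D},M)$.

The space $(X\times S)/R$ fibers over $\R P^{N-1}$ with fiber $X$. The skeleta of the base give $\cB^j(X,X')$ a natural filtration of length $N$, whose quotients are subquotients of the groups $H^{j-i}(X,X')$, $0\leq i<N$. Consequently
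\begin{equation}\label{e:Ntimes}
\dim\cB^*(X,X')\leq N\dim H^*(X,X').
\end{equation}
Furthermore, a composition of $N$ equivariant maps, each of which is zero in ordinary cohomology in the degrees $j-N+1,\dots,j$, is zero on $\cB^j$. With $C'=C_0+ND+\lambda N$ we obtain:
\begin{align}
\cB^j_{a+ND}\to\cB^j_a\quad&\text{is zero if }a<\lambda j-C',\label{e:high}\\
\cB^j(\Lambda,\Lambda^{a+ND})\to\cB^j(\Lambda,\Lambda^a)\quad&\text{is zero if }a>\lambda j+C'.\label{e:low}
\end{align}
These imply (i), with $C_1=C'+ND$.

Set $D_1=2C'+\lambda+1+ND$. We claim that a class $x\in\cB_a^j$ that extends to $\Lambda^{a+D_1}$ belongs to $V_a$. If $a<\lambda j-C'$, then $x=0$ by \eqref{e:high}. Otherwise $a'=a+D_1-ND$ is larger than $\lambda(j+1)+C'$. Choose an extension of $x$ to $\Lambda^{a'+ND}$ and restrict it to $\Lambda^{a'}$. The obstruction to extending this restriction to $\Lambda$ lies in the image of the map \eqref{e:low} in degree $j+1$ at the level $a'$, so it vanishes. This proves the claim. Hence $\cB_a/V_a$ embeds in $\cB^*(\Lambda^b,\Lambda^a)$ for $b\geq a+D_1$, and (ii) follows from \eqref{e:Ntimes}.

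Let $\beta(j)$ be the number of basis elements of $\cB_\infty$, as in Lemma~\ref{l:truncated}(i), of degree at most $j$. By (i), there are integers $j_-\leq j_+$, whose difference is bounded independently of $a$, such that $\cB_\infty\to\cB_a$ is injective in degrees at most $j_-$ and zero in degrees greater than $j_+$. Then $\dim V_a\leq n\beta(j_+)$ and $\dim w^{n-1}V_a\geq\beta(j_--n+1)$. Thus $\kappa(V_a)\leq4n(j_+-j_-+n)$.
\end{proof}

\subsection{Doubling the level}\label{s:doubling}
We write $O_a\subset V_a$ for the image of $\cO$. The first inequality of the next lemma, and the injectivity of $e$, are the counterparts in our truncated setting of the doubling theorem of \cite{OAI26}. The inequality \eqref{e:kappa} is the one that leads to periodicity.

\begin{lem}\label{l:doubling}
If $2a>0$ is a regular value, then $\delta(2a)\geq\delta(a)$. If equality holds, then multiplication by $e$ is injective on $O_{2a}$, and
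\begin{equation}\label{e:kappa}
\kappa(V_{2a})\geq\kappa(V_a)+2\kappa(O_{2a}).
\end{equation}
\end{lem}

\begin{proof}
The group $R$ acts freely on $\Lambda^{2a}\times S$, and $\tau$ induces an involution of the quotient. Since $r\tau$ has no fixed points on $S$, the fixed point set of this involution is $(\Lambda^a\times S)/R$. Up to equivariant homotopy equivalence these spaces are compact manifolds. So $\cA_{2a}$ is a finitely generated $\F[v]$-module, and the localization theorem \cite[Chapter~VII]{Bre72} applies: the kernel of
\[
f:\cA_{2a}\to\cB_a\otimes\F[v]
\]
is the $v$-torsion submodule $T$, and $\cA_{2a}$ has rank $\dim\cB_a$. Let $t$ be the number of cyclic summands of $T$. The sequence \eqref{e:gysin} gives
\begin{equation}\label{e:smith}
\dim\cB_{2a}=\dim\cB_a+2t,\qquad\dim\rho T=t.
\end{equation}

Let $J\subset\cA_{2a}$ be the image of $\cA_\infty$, and set $U=(\rho J+\rho T)/\rho T$. The free $\F[v]$-module $\bar J=J/(J\cap T)$ embeds in $V_a\otimes\F[v]$ by means of $f$, compatibly with $w$. On the other hand, $U$ is a quotient of $\bar J/v\bar J$, so that $w^iU$ is a quotient of $w^i\bar J/vw^i\bar J$. Therefore
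\begin{equation}\label{e:ranks}
\dim w^iU\leq\rank_{\F[v]}w^i\bar J\leq\dim w^iV_a\qquad\text{for all }i\geq0.
\end{equation}
Write $O=O_{2a}$. By Lemma~\ref{l:truncated}, we have $O\subset\rho T\cap\rho J$ and $V_{2a}=\rho J+eO$. Using \eqref{e:ranks} with $i=0$, we find
\begin{equation}\label{e:count}
\dim V_{2a}\leq\dim\rho J+\dim eO\leq(\dim U+t)+t\leq\dim V_a+2t.
\end{equation}
Subtracting this from \eqref{e:smith} gives $\delta(2a)\geq\delta(a)$.

Assume now that $\delta(2a)=\delta(a)$. Then all the inequalities in \eqref{e:count} are equalities. In particular $\dim eO=t$. Hence $O=\rho T$, the class $e$ is injective on $O$, and
\begin{equation}\label{e:equality}
V_{2a}=\rho J\oplus eO,\qquad U=\rho J/O,\qquad\dim V_{2a}=\dim V_a+2\dim O.
\end{equation}
The image of $\cO+\cE$ is contained in $\rho J$ and, together with $eO$, it spans $V_{2a}$. It is therefore equal to $\rho J$.

We claim that
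\begin{equation}\label{e:intersection}
(w^{n-1}\rho J)\cap O=w^{n-1}O.
\end{equation}
It is enough to show that, if $y\in w^{n-1}\cE$ is homogeneous and $y|_{2a}\in O$, then $y|_{2a}=0$. By Lemma~\ref{l:truncated}(ii), the degree of $y$ is $0$ or $n$ modulo $2\nu$. The module $\cO$ lives in the degrees $n-1,\dots,2n-2$ modulo $2\nu$, which settles the first case. In the second case, $ey$ belongs to $w^{n-1}\cB_\infty$ and has degree $2n\equiv2$ modulo $\nu$. But $w^{n-1}\cB_\infty$ lives in the degrees $0$ and $n$ modulo $\nu$, and these differ from $2$ because $n\geq3$. Thus $ey=0$. As $e$ is injective on $O$, we get $y|_{2a}=0$, and \eqref{e:intersection} is proved.

Combining \eqref{e:equality}, \eqref{e:intersection} and \eqref{e:ranks}, we obtain
\[
\dim w^{n-1}V_{2a}=\dim w^{n-1}U+2\dim w^{n-1}O\leq\dim w^{n-1}V_a+2\dim w^{n-1}O.
\]
Together with the last identity in \eqref{e:equality}, this is \eqref{e:kappa}.
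\end{proof}

\section{Multiplicity results}

\subsection{Spheres with bounded loop homology}\label{s:proof_besse}
For a non-zero homogeneous class $x\in\cB_\infty$, let
\[
c(x)=\sup\{a>0\mid x|_a=0\}.
\]
This number is positive, and $|c(x)-\lambda\deg x|\leq C_1$ by Lemma~\ref{l:bounds}(i). We first record a Lusternik--Schnirelmann lemma.

\begin{lem}\label{l:LS}
Let $L=c(x)$. If $(ew^{n-1}x)|_b\neq0$ for every $b>L$, then every unit speed geodesic is $L$-periodic.
\end{lem}

\begin{proof}
Let $SM$ be the unit tangent bundle, and let $Z\subset SM$ be the compact set of $L$-periodic points of the geodesic flow. Suppose that $Z\neq SM$. Choose an open set $\Omega\neq SM$ that contains $Z$ and is invariant under $u\mapsto-u$. Fix $\sigma>0$ such that $\sigma L$ is smaller than the injectivity radius. On a small open $R$-invariant neighborhood $W$ of the critical set of $F$ at level $L$, the direction of the vector
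\[
\exp_{\gamma(0)}^{-1}\gamma(\sigma)-\exp_{\gamma(0)}^{-1}\gamma(-\sigma)
\]
defines a continuous map $\psi:W\to\Omega$ with $\psi(r\gamma)=-\psi(\gamma)$. The restrictions of $e$ and $w$ to $W$ are pulled back from $\Omega/\pm$. This is a proper open subset of the closed connected $(2n-1)$-manifold $SM/\pm$, so its cohomology vanishes in degree $2n-1$. Hence $ew^{n-1}$ vanishes on $W$.

For some $\epsilon\in(0,L)$, the gradient flow deforms $\Lambda^{L+\epsilon}$ into $\Lambda^{L-\epsilon}\cup W$, equivariantly and fixing $M$. Since $x$ vanishes on $(\Lambda^{L-\epsilon},M)$, the product $ew^{n-1}x$ vanishes on $(\Lambda^{L-\epsilon}\cup W,M)$. It then vanishes on $(\Lambda^{L+\epsilon},M)$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:besse}]
Suppose that $g$ is Besse. By Wadsley's theorem \cite{Wad75}, the geodesic flow is a circle action on $SM$, with finitely many isotropy groups. Hence the critical values of $F$ lie in a discrete subgroup of $\R$. The critical set at each positive level is the fixed point set of an element of the circle. It is non-degenerate in the sense of Bott, and it is one of finitely many closed manifolds. By the Morse--Bott inequalities, $g$ has bounded loop homology.

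Conversely, suppose that $g$ has bounded loop homology. By Lemma~\ref{l:bounds}, the integer-valued functions $\delta(a)$ and $\kappa(V_a)$ are bounded on the set of regular values. Among the regular values that maximize $\delta$, choose one that maximizes $\kappa(V_a)$. Let $\Delta$ be an open interval of regular values around it. Both functions are constant on $\Delta$.

Let $b$ be a regular value in $2^i\Delta$, with $i\geq1$. The numbers $b/2^i,\dots,b/2,b$ are all regular. By Lemma~\ref{l:doubling}, $\delta$ does not decrease along this sequence, so it is maximal throughout. Thus \eqref{e:kappa} holds at each step, and $\kappa(V_a)$ does not decrease along the sequence either. By the choice of $\Delta$ it is constant. The last step now gives:
\begin{equation}\label{e:stable}
O_b\text{ is free over }\F[w]/(w^n),\text{ and }e\text{ is injective on }O_b.
\end{equation}

For each odd $m$, let $x_m\in\cO$ be a basis element of degree $d_m$. The values $c(x_m)$ are within $C_1$ of the arithmetic progression $\lambda d_m$, whereas the intervals $2^i\Delta$ become arbitrarily long. We can therefore fix $m$ and $i\geq1$ such that $L=c(x_m)\in2^i\Delta$.

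Let $b\in2^i\Delta$ be a regular value larger than $L$. Then $x_m|_b\neq0$. This class has degree $n-1$ modulo $2\nu$, while $wO_b$ lives in the degrees $n,\dots,2n-2$ modulo $2\nu$. So $x_m|_b\notin wO_b$. In a free $\F[w]/(w^n)$-module, the kernel of $w^{n-1}$ is the image of $w$. By \eqref{e:stable} we conclude that $w^{n-1}x_m|_b\neq0$, and then that $ew^{n-1}x_m|_b\neq0$. Regular values are dense, so $b$ can be taken arbitrarily close to $L$. Lemma~\ref{l:LS} shows that $g$ is Besse.
\end{proof}

\subsection{Isometries with finitely many invariant geodesics}\label{s:proof_main}
The link between the two theorems of the introduction holds on any closed manifold.

\begin{prop}\label{p:roots}
Let $(M,g)$ be a closed connected Riemannian manifold. If an isometry $I$ in the identity component of the isometry group has finitely many invariant geodesics, then $g$ has bounded loop homology.
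\end{prop}

\begin{proof}
By Lemma~\ref{l:GT}, the $I$-invariant geodesics are closed. Let $\gamma_1,\dots,\gamma_q$ be these geodesics, parametrized by arc length and listed with both orientations, and let $\ell_1,\dots,\ell_q$ be their minimal periods. The positive critical values of $F$ on $\Lambda(M;I)$ are isolated, and each one corresponds to at most $q$ critical circles. By Lemma~\ref{l:GT} there is a constant $C_2$ such that, for all $c>0$ and all sufficiently small $\epsilon>0$,
\begin{equation}\label{e:level}
\dim H_*(\{F<c+\epsilon\},\{F<c-\epsilon\})\leq C_2\qquad\text{in }\Lambda(M;I).
\end{equation}

The identity component of the isometry group is a compact connected Lie group, so $I=\exp X$ for some Killing field $X$. Let $k$ be a power of two, and set $I_k=\exp(X/k)$. The formula $\zeta\mapsto I_k^{-1}\zeta(\cdot+1/k)$ generates an action of $\Z/k$ on $\Lambda(M;I)$ that preserves $F$. The map $\gamma\mapsto\gamma(k\,\cdot)$ identifies $\Lambda(M;I_k)$ with its fixed point set, and multiplies $F$ by $k$. We apply the Smith inequality for the $2$-group $\Z/k$ \cite[Chapter~III]{Bre72} to finite-dimensional models of the pairs in \eqref{e:level}. It shows that \eqref{e:level} also holds in $\Lambda(M;I_k)$, with the same constant $C_2$.

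Every $I_k$-invariant geodesic is $I$-invariant. Hence a positive critical value $c$ of $F$ on $\Lambda(M;I_k)$ satisfies $I_k(\gamma_j(s))=\gamma_j(s+c)$ for some $j$ and all $s$. For each $j$, this determines $c$ modulo $\ell_j$. An interval $[a,b]$ with $a>0$ therefore contains at most $\sum_j(1+(b-a)/\ell_j)$ critical values. By the subadditivity of Betti numbers, there is a constant $C$, independent of $k$, such that
\begin{equation}\label{e:window}
\dim H_*(\{F<b\},\{F<a\})\leq C(1+b-a)\qquad\text{in }\Lambda(M;I_k),
\end{equation}
for all regular values $0<a<b$.

The map $\Phi_k:\Lambda\to\Lambda(M;I_k)$ given by $\Phi_k(\gamma)(s)=\exp(sX/k)\gamma(s)$ is a homeomorphism. The function $F_k=F\circ\Phi_k$ is the $L^2$-norm of $\dot\gamma+X(\gamma)/k$, so $|F_k-F|\leq\max|X|/k$.

Let $0<a<b$ be regular values of $F$ on $\Lambda$. Choose $\epsilon\in(0,\min\{a,b-a,1\})$ such that $F$ has no critical values within $\epsilon$ of $a$ or $b$. Choose $k$ with $\max|X|/k<\epsilon/2$, and regular values $a',b'$ of $F_k$ at distance less than $\epsilon/2$ from $a,b$ respectively. We have inclusions
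\[
(\Lambda^{b-\epsilon},\Lambda^{a-\epsilon})\subset(\{F_k<b'\},\{F_k<a'\})\subset(\Lambda^{b+\epsilon},\Lambda^{a+\epsilon}).
\]
Their composition induces an isomorphism in homology, and the outer pairs have the homology of $(\Lambda^b,\Lambda^a)$. By \eqref{e:window}, $\dim H_*(\Lambda^b,\Lambda^a)\leq C(2+b-a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $I$ has finitely many invariant geodesics, then $g$ has bounded loop homology by Proposition~\ref{p:roots}, and it is Besse by Theorem~\ref{t:besse}.
\end{proof}

The isometry $I=\exp X$ lifts to any finite cover, as the time-one map of the lifted Killing field. Invariant geodesics of the lift project to $I$-invariant geodesics, and each geodesic has finitely many lifts. So the property of having finitely many invariant geodesics passes to finite covers. This gives the extension of Theorem~\ref{t:main} to finite quotients of spheres mentioned in the introduction.

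\begin{proof}[Proof of Corollary~\ref{c:three}]
Suppose that $I$ has finitely many invariant geodesics. If $\pi_1(M)$ is finite, then $M$ is covered by $S^3$ by Perelman's theorem \cite{MT07}, and the metric is Besse by Theorem~\ref{t:main}. We show that $\pi_1(M)$ cannot be infinite.

If the identity component of the isometry group is trivial, then $I=\id$, and an infinite fundamental group is excluded by Rademacher--Taimanov \cite{RT22}. Otherwise $M$ has an effective circle action. After passing to the orientation cover, $M$ is then either Seifert fibered, or a connected sum of lens spaces and copies of $S^1\times S^2$ \cite{Orl72}. In both cases, if $\pi_1(M)$ is infinite, some finite cover has fundamental group $\Z$ or first Betti number at least two. We replace $M$ by this cover.

The case $\pi_1(M)\cong\Z$ is excluded by \cite{MM17}. If the first Betti number is at least two, the number of homology classes represented by loops in $\Lambda^b$ grows at least quadratically in $b$. So does $\dim H_0(\Lambda^b)$, and this contradicts Proposition~\ref{p:roots}.
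\end{proof}

\begin{thebibliography}{CGG24}

\bibitem[BH84]{BH84} V.~Bangert and N.~Hingston, \emph{Closed geodesics on manifolds with infinite abelian fundamental group}, J. Differential Geom. \textbf{19} (1984), 277--282.

\bibitem[Bre72]{Bre72} G.~E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[CDZ26]{CDZ26} Z.~Chen, S.~Deng, and H.~Zhang, \emph{Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces}, arXiv:2610.21054, 2026.

\bibitem[\c{C}GG24]{CGG24} E.~\c{C}ineli, V.~L. Ginzburg, and B.~Z. G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures}, arXiv:2410.13093, 2024.

\bibitem[Dit26]{Dit26} J.~Dittmer, \emph{The Berger conjecture for three dimensional manifolds}, arXiv:2610.41006, 2026.

\bibitem[GM69]{GM69} D.~Gromoll and W.~Meyer, \emph{Periodic geodesics on compact Riemannian manifolds}, J. Differential Geom. \textbf{3} (1969), 493--510.

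\bibitem[Gro73]{Gro73} K.~Grove, \emph{Condition (C) for the energy integral on certain path spaces and applications to the theory of geodesics}, J. Differential Geom. \textbf{8} (1973), 207--223.

\bibitem[Gro74]{Gro74} K.~Grove, \emph{Isometry-invariant geodesics}, Topology \textbf{13} (1974), 281--292.

\bibitem[GT78]{GT78} K.~Grove and M.~Tanaka, \emph{On the number of invariant closed geodesics}, Acta Math. \textbf{140} (1978), 33--48.

\bibitem[Hin84]{Hin84} N.~Hingston, \emph{Equivariant Morse theory and closed geodesics}, J. Differential Geom. \textbf{19} (1984), 85--116.

\bibitem[Hin88]{Hin88} N.~Hingston, \emph{Isometry-invariant geodesics on spheres}, Duke Math. J. \textbf{57} (1988), 761--768.

\bibitem[HR13]{HR13} N.~Hingston and H.-B. Rademacher, \emph{Resonance for loop homology of spheres}, J. Differential Geom. \textbf{93} (2013), 133--174.

\bibitem[Kat73]{Kat73} A.~B. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{37} (1973), 539--576.

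\bibitem[Kli78]{Kli78} W.~Klingenberg, \emph{Lectures on closed geodesics}, Springer, 1978.

\bibitem[LS17]{LS17} S.~Lin and B.~Schmidt, \emph{Real projective spaces with all geodesics closed}, Geom. Funct. Anal. \textbf{27} (2017), 631--636.

\bibitem[Maz15]{Maz15} M.~Mazzucchelli, \emph{Isometry-invariant geodesics and the fundamental group}, Math. Ann. \textbf{362} (2015), 265--280; arXiv:1409.7249.

\bibitem[MM17]{MM17} L.~Macarini and M.~Mazzucchelli, \emph{Isometry-invariant geodesics and the fundamental group, II}, Adv. Math. \textbf{308} (2017), 671--698; arXiv:1504.05685.

\bibitem[MS22]{MS22} M.~Mazzucchelli and S.~Suhr, \emph{A min-max characterization of Zoll Riemannian metrics}, Math. Proc. Cambridge Philos. Soc. \textbf{172} (2022), 591--615.

\bibitem[MT07]{MT07} J.~Morgan and G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Amer. Math. Soc., 2007.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Infinitely many closed geodesic images on every Riemannian sphere}, preprint, September 2026, github.com/openai/math.

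\bibitem[Orl72]{Orl72} P.~Orlik, \emph{Seifert manifolds}, Lecture Notes in Math. 291, Springer, 1972.

\bibitem[Rad89]{Rad89} H.-B. Rademacher, \emph{Metrics with only finitely many isometry invariant geodesics}, Math. Ann. \textbf{284} (1989), 391--407.

\bibitem[RT22]{RT22} H.-B. Rademacher and I.~A. Taimanov, \emph{Closed geodesics on connected sums and 3-manifolds}, J. Differential Geom. \textbf{120} (2022), 557--573.

\bibitem[RW17]{RW17} M.~Radeschi and B.~Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. \textbf{210} (2017), 911--962.

\bibitem[She22]{She22} E.~Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. \textbf{195} (2022), 775--839.

\bibitem[Tan82]{Tan82} M.~Tanaka, \emph{On the existence of infinitely many isometry-invariant geodesics}, J. Differential Geom. \textbf{17} (1982), 171--184.

\bibitem[VS76]{VS76} M.~Vigu\'e-Poirrier and D.~Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. \textbf{11} (1976), 633--644.

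\bibitem[Wad75]{Wad75} A.~W. Wadsley, \emph{Geodesic foliations by circles}, J. Differential Geom. \textbf{10} (1975), 541--549.

\end{thebibliography}

\end{document}
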